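\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\DeclareMathOperator{\HD}{HD}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}

\title{Gaps and rigidity of Lagrange spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every cusped hyperbolic surface has a Lagrange spectrum, and that of the modular surface is the classical spectrum $L$. We show that $L$, as a subset of the real line, determines the modular surface up to commensurability. In fact, the $C^1$ geometry of $L$ near one endpoint of one gap suffices. For two arbitrary cusped surfaces with the same Lagrange spectrum, we prove that suitable conjugates of their Fuchsian groups share a non-elementary subgroup. In particular, the Lagrange spectrum of a Veech surface determines its trace field. An isospectral deformation shows that commensurability fails in general. The proofs renormalise the spectrum twice at endpoints of gaps and then apply theorems of Laurent and of Benoist--Quint.
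\end{abstract}

\maketitle

\section{Introduction}

The \emph{Lagrange spectrum} $L$ is the set of finite values of
\[\limsup_{q\to\infty}\ \max_{p\in\Z}\frac{1}{q|q\alpha-p|}\]
as $\alpha$ runs over the irrational numbers. It starts with Markov's discrete sequence converging to $3$ and ends with a half-line, found by Hall~\cite{Ha47} and determined by Freiman~\cite{Fr75}. Between the two, the Hausdorff dimension $\HD(L\cap(0,t))$ grows continuously~\cite{Mo18} and first reaches $1$ at $t=3.334384\ldots$~\cite{MMPV22}. Recent work has produced infinitely many gaps of the closely related Markov spectrum just below the half-line~\cite{JMM24}, boundary sets of positive dimension~\cite{EMM26} and bounded intervals~\cite{Ya26}. The classical theory is presented in~\cite{CF89}.

The definition extends to hyperbolic surfaces. By a \emph{cusped lattice} we mean a non-uniform lattice $\Gamma\subset\PSL_2(\R)$ together with a $\Gamma$-invariant family of horoballs in $\HH$, one at each parabolic fixed point. The horoballs need not be disjoint. For each of them, choose $g_B\in\PSL_2(\R)$ with $g_B(B)=\{\im z\geq1\}$, and define the \emph{height}
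\[H(z):=\max_B\,2\im g_B(z).\]
The \emph{Lagrange spectrum} $L(\Gamma)$ is the set of finite values of $\limsup_{\tau\to+\infty}H(c(\tau))$, where $c$ runs over the geodesics of $\HH$. For $\PSL_2(\Z)$ and the orbit of $\{\im z\geq 1\}$, we recover $L$. Replacing $\Gamma$ by a subgroup of finite index does not change the spectrum.

These sets have been studied in order to find their minima~\cite{HS86}, to prove that they are closed~\cite{Ma03,PP09} and to show that they contain half-lines~\cite{AMU20}. We consider the inverse problem: what does $L(\Gamma)$ remember about $\Gamma$? The spectrum comes with no marking and no multiplicities, and all geodesics that go far enough into a cusp are lost in the half-line. The information has to be read from the gaps.

We call $L(\Gamma)\cap I$, where $I$ is an open interval, a \emph{piece} of the spectrum. Two pieces $L(\Gamma)\cap I$ and $L(\Gamma')\cap I'$ are \emph{equivalent} if an increasing $C^1$ diffeomorphism $I\to I'$ sends the first onto the second.

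\subsection{Rigidity of the classical spectrum}

\begin{theorem}\label{t:main1}
If a cusped lattice $\Gamma'$ satisfies $L(\Gamma')=L$, then $\Gamma'$ is commensurable with a conjugate of $\PSL_2(\Z)$. The same holds if a piece of $L$ containing $\sqrt{480}/7=3.1298\ldots$ is equivalent to a piece of $L(\Gamma')$.
\end{theorem}

No assumption is made on the genus, the number of cusps or the traces of $\Gamma'$.

\subsection{Arbitrary cusped surfaces}

A piece $L(\Gamma)\cap I$ is \emph{thin} if it has an accumulation point in $I$ and its Hausdorff dimension is less than $1$.

\begin{theorem}\label{t:main2}
Let $\Gamma$ and $\Gamma'$ be cusped lattices. If a thin piece of $L(\Gamma)$ is equivalent to a piece of $L(\Gamma')$, then $\Gamma\cap g\Gamma'g^{-1}$ is non-elementary for some $g\in\PGL_2(\R)$. Every Lagrange spectrum has a thin piece, so this conclusion holds whenever $L(\Gamma)=L(\Gamma')$.
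\end{theorem}

Hubert--Marchese--Ulcigrai~\cite{HMU15} defined Lagrange spectra of translation surfaces. For a Veech surface, their spectrum is that of the Veech group with the height $2/\mathrm{systole}^2$: the shortest saddle connection in each periodic direction provides the horoball. The trace field of a Veech group is generated by the trace of any hyperbolic element~\cite{KS00}, and it equals $\Q$ exactly for affine images of square-tiled surfaces~\cite{GJ00}. Theorem~\ref{t:main2} therefore gives:

\begin{corollary}
Veech surfaces with the same Lagrange spectrum have the same trace field. In particular, the spectrum detects whether a Veech surface is an affine image of a square-tiled surface.
\end{corollary}

In the generality of Theorem~\ref{t:main2}, one cannot ask for commensurability.

\begin{theorem}\label{t:main3}
There are uncountably many cusped lattices, pairwise non-commensurable up to conjugacy, with the same Lagrange spectrum.
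\end{theorem}

\subsection{Method and earlier work}

Dietz~\cite{Di85} related endpoints of gaps of $L$ to eventually periodic continued fractions. Jeffreys--Matheus--Moreira~\cite{JMM24}, following~\cite{Mo96}, renormalised the Markov spectrum at such an endpoint in order to construct gaps. We use the same renormalisation to recover the lattice from the gaps.

Section~\ref{s:prelim} contains preliminaries. In Section~\ref{s:renorm} we show that a first renormalisation turns the spectrum into sums of Cantor sets. In Section~\ref{s:compare} a second one separates the summands: the endpoints of small gaps solve an exponential equation, whose poles are matched by Laurent's theorem. We then pass from Cantor sets to groups with the theorem of Benoist--Quint, whose use for Diophantine approximation on fractals goes back to~\cite{SW19}. Theorems~\ref{t:main1} and~\ref{t:main2} are deduced in Section~\ref{s:proofs}, and Theorem~\ref{t:main3} is proved in Appendix~\ref{app:flex}.

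Our results do not settle Berstein's conjecture that $[4.1,4.52]\subset L$, nor the question in~\cite{Mo18} on the monotonicity of the local dimension of $L$.

\section{Horseshoes and their Cantor sets}\label{s:prelim}

\subsection{Preliminaries}

From now on, lattices are torsion-free. For a geodesic $c$ with endpoints $\xi,\eta$, put
\[h_B(c):=|g_B(\xi)-g_B(\eta)|\qquad\text{and}\qquad m(c):=\sup_Bh_B(c)=\sup_\tau H(c(\tau)).\]
By Maucourant's theorem~\cite{Ma03,PP09}, $L(\Gamma)$ is the closure of the set of values of $m$ on closed geodesics.

Choose coordinates in which $c(\tau)=ie^\tau$. If $B$ is based at $\omega$ and $\tau_B:=\log|\omega|$, then $2\im g_B(c(\tau))=h_B(c)/\cosh(\tau-\tau_B)$. Moreover, the geodesic $c'$ from $\xi$ to $1/\zeta$ satisfies
\begin{equation}\label{e:height}
h_B(c')=h_B(c)\,\frac{|1-\xi\zeta|}{|1-\xi/\omega|\,|1-\zeta\omega|}.
\end{equation}

We use the usual coding by cutting sequences. Fix an ideal fundamental polygon $P$. Its side pairings form a free basis of $\Gamma$ together with the inverses, and we write $\gamma_w\in\Gamma$ for the element spelled by a finite word $w$. A geodesic crossing $P$ with non-parabolic endpoints is coded by a bi-infinite reduced word $z$, and we denote it by $c(z)$.

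The words that turn at most $N$ times in a row around a vertex form a subshift of finite type $\Sigma_N$. Given $t$, it contains all words with $m(c(z))\leq t$ once $N$ is large. Let $f(z)$ be the maximum of $H$ on $c(z)\cap P$. This function is continuous on $\Sigma_N$, and $m(c(z))$ is its supremum along the orbit of $z$. In $\Sigma_N$, the number of letters read is comparable with the time elapsed along the geodesic. Two futures that separate at time $\tau$ give endpoints at distance $\asymp e^{-\tau}$ on the circle.

A \emph{horseshoe} is an infinite transitive subshift of finite type $X\subset\Sigma_N$. We present it by a strongly connected graph whose vertices are its words of some fixed length. For a vertex $v$, the \emph{tail set} $K_v\subset\partial\HH$ consists of the endpoints of the infinite paths starting at $v$. For each $k$, it is the disjoint union of the \emph{cylinders} $\gamma_w(K_{v'})$, where $w$ runs over the paths of length $k$ from $v$ and $v'$ is the end of $w$.

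Tail sets are regular Cantor sets in the sense of~\cite{PT93}. Their Hausdorff and box dimensions equal a number $D_X>0$, and the $D_X$-dimensional measure of a cylinder is comparable with its diameter to the power $D_X$. This number is the exponent of convergence of $\sum_we^{-s\,d(i,\gamma_wi)}$, where $w$ runs over the loops at $v$. These loops generate a non-elementary subgroup $\Gamma_X\subset\Gamma$, well defined up to conjugacy.

Reversing time gives a horseshoe with the same dimension and the same group. An \emph{$X$-set} is a compact set $g(K)\subset\R$, where $g\in\PGL_2(\R)$ and $K$ is a tail set of $X$ or of its reverse.

\subsection{Three lemmas on $X$-sets}

\begin{lemma}\label{l:cone}
Let $x_0$ be a point of an $X$-set $g(K)$ that is isolated from the left. Then the path of $x_0$ is eventually periodic. There are a M\"obius coordinate $u$, given by
\[x-x_0=\frac{u}{1-\kappa u},\]
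a number $\lambda>1$ and a closed set $U=\lambda U\subset[0,\infty)$ that coincides with $u(g(K))$ near $0$. The map $u\mapsto\lambda u$ is an element of $g\Gamma g^{-1}$ written in this coordinate.
\end{lemma}

\begin{proof}
The point $x_0$ is an extreme point of all small cylinders $g\gamma_w(K_{v'})$ containing it. Hence $(g\gamma_w)^{-1}(x_0)$ takes finitely many values, and the path is eventually periodic. Its period gives a hyperbolic element of $g\Gamma g^{-1}$ that fixes $x_0$ and maps a small cylinder $C\ni x_0$ onto a smaller one. Let $u$ conjugate this element to $u\mapsto u/\lambda$, and put $U=\bigcup_{n\geq0}\lambda^nu(C)$.
\end{proof}

We call the positive multiples of such a set $U$ \emph{$X$-cones}. Each bounded part of an $X$-cone lies in an $X$-set that is relatively open in the cone. So Lemma~\ref{l:cone} applies again at any point $x_0$ of a cone that is isolated from the left. In this situation,
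\begin{equation}\label{e:kappa}
x_0\neq0\quad\Longrightarrow\quad\kappa\neq0.
\end{equation}
Otherwise, a conjugate of $\Gamma$ would contain hyperbolic elements with fixed points $\{0,\infty\}$ and $\{x_0,\infty\}$, which is impossible in a discrete group.

\begin{lemma}\label{l:dim}
If $K$ and $K'$ are $X$-sets, then $\HD(K+K')=\min\{1,2D_X\}$. The image of $K\times K'$ under a minimum of finitely many functions $g(x)+g'(y)$, where $g,g'$ are M\"obius maps without poles on $K,K'$, has the same dimension.
\end{lemma}

\begin{proof}
Moreira's formula~\cite{Mo23} states that $\HD(K+K')=\min\{1,\HD(K)+\HD(K')\}$ for $C^2$ regular Cantor sets, provided that no $C^2$ coordinate $\phi$ makes the second derivatives of all branches of $K$ vanish on $K$.

Suppose that such a coordinate exists. For the branch $\gamma$ given by any loop, the function $Q=\phi''/\phi'$ satisfies $Q=\gamma'\cdot Q\circ\gamma+\gamma''/\gamma'$ on $K$. The only bounded solution is $Q(x)=-2/(x-\gamma^-)$, where $\gamma^-$ is the repelling fixed point. Distinct loops of the same length have distinct repelling points, a contradiction.

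For the last assertion, one of the finitely many functions realises the minimum on a non-empty open subset of $K\times K'$. This subset contains a product of $X$-sets.
\end{proof}

\begin{lemma}\label{l:BQ}
Let $X$ and $X'$ be horseshoes of $\Gamma$ and $\Gamma'$. Suppose that an $X$-set and an $X'$-set meet in a set $E$ with $\HD(E)=D_X$. Then a finite index subgroup of $\Gamma_X$ lies in a $\PGL_2(\R)$-conjugate of $\Gamma'$.
\end{lemma}

\begin{proof}
After conjugating $\Gamma'$, and reversing $X$ if necessary, we may assume that $E\subset K_v$ and that the rays from $i$ to the points of $E$ stay in a fixed compact subset of $\Gamma'\backslash\HH$. If the cylinder of a path $w$ meets $E$, then $\gamma_wi$ is at bounded distance from one of these rays. So $\Gamma'\gamma_w$ lies in a fixed compact set $\mathcal{K}\subset\Gamma'\backslash\PSL_2(\R)$.

Suppose that, for some $k$, every path has an extension by $k$ letters whose cylinder misses $E$. Then the cylinders of generation $nk$ meeting $E$ have total measure $O(\theta^n)$ with $\theta<1$. Their diameters are at least $\rho^n$ for some $\rho>0$. This gives $\HD(E)<D_X$, contrary to the hypothesis.

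Hence, for each $k$, there is a path $w_k$ all of whose extensions by $k$ letters meet $E$. Adding boundedly many letters and reindexing, we may take $w_k$ to end at $v$. Any limit point $y$ of $\Gamma'\gamma_{w_k}$ then satisfies $y\gamma_w\in\mathcal{K}$ for every loop $w$ at $v$.

By Benoist--Quint~\cite{BQ11}, every orbit of a Zariski dense subsemigroup of $\PSL_2(\R)$ on $\Gamma'\backslash\PSL_2(\R)$ is finite or dense. The loops form such a semigroup, and the orbit of $y$ is bounded in a non-compact space. Therefore it is finite. The group $\Gamma_X$ permutes this finite set, and the stabiliser of a point is the required subgroup.
\end{proof}

\section{Renormalisation at the endpoint of a gap}\label{s:renorm}

For a horseshoe $X$, let $L_X\subset L(\Gamma)$ be the closure of the set of values of $m$ on the periodic words of $X$. Its largest element is $\max_Xf$.

\begin{lemma}\label{l:gap}
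If $t\notin L(\Gamma)$, then the periodic words with $m<t$ are exactly the periodic words of a subshift of finite type. Consequently, $L(\Gamma)\cap(0,t)$ is the union of a finite set and of the sets $L_X$, where $X$ runs over the finitely many infinite transitive components of this subshift.
\end{lemma}

\begin{proof}
Take $\varepsilon>0$ with $[t,t+\varepsilon]\cap L(\Gamma)=\varnothing$. Take $r$ such that $f$ varies by less than $\varepsilon$ when $z_{-r}\ldots z_r$ is fixed. Allow those blocks on which $f$ takes a value at most $t$. The resulting subshift contains all words with $m<t$. Its periodic words have $m\leq t+\varepsilon$, and hence $m<t$.
\end{proof}

We call these components the \emph{horseshoes below $t$}. For the rest of this section, we fix any horseshoe $X$ and put $\nu=\max_Xf$.

\subsection{Summits}

A \emph{summit} is a pair $\sigma=(c,B)$, where $c$ is a $\Gamma$-translate of a geodesic coded by $X$ and $h_B(c)=\nu$. The geodesics of $X$ near $c$ are obtained by moving the two endpoints independently in two cylinders. Since $h_B\leq\nu$ on all of them, each endpoint can only move towards the other one in the coordinate $g_B$. Denoting the backward and forward displacements by $x$ and $y$, we get
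\begin{equation}\label{e:summit}
\nu-h_B=x+y,\qquad(x,y)\in K^-_\sigma\times K^+_\sigma,
\end{equation}
where $K_\sigma^\pm$ are $X$-sets with minimum $0$.

Thus summits are isolated. The pairs $(c,B)$ with $c$ in $X$ and $h_B(c)\geq\nu/2$ form a compact set modulo $\Gamma$, so there are finitely many summits modulo $\Gamma$. By Lemma~\ref{l:cone}, their words are eventually periodic in both directions.

Parametrise $c$ so that $\tau_B=0$. For $x,y\geq0$, define
\[\Phi_\sigma(x,y):=\inf\{e^{-\tau}x+e^{\tau}y:\ H(c(\tau))=\nu\}\leq x+y.\]
By~\eqref{e:height}, these linear forms are the first order terms of $\nu-h_{B'}$ for the summits $(c,B')$ on the same geodesic. If there are infinitely many of these, then two are $\Gamma$-equivalent. In that case $c$ is closed, the times $\tau$ form a discrete periodic set, and $\Phi_\sigma$ vanishes on the axes. In all cases, near a point where it is positive, $\Phi_\sigma$ is the minimum of finitely many of the linear forms.

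\subsection{The limit set}

Closed subsets $A_n\subset\R$ \emph{converge} to $A$ if every point of $A$ is a limit of points $a_n\in A_n$, and every limit point of such a sequence lies in $A$. Every sequence has a convergent subsequence, and limits are closed.

\begin{proposition}\label{p:limit}
\leavevmode
\begin{itemize}
\item[(i)] Every sequence $s_n\downarrow0$ has a subsequence along which $(\nu-L_X)/s_n$ converges to
\[A_X=\bigcup_\sigma\Phi_\sigma(T_\sigma^-\times T^+_\sigma),\]
where $T^\pm_\sigma=\lim K^\pm_\sigma/s_n$ are $X$-cones. Every $a\in A_X$ has a \emph{representation}, that is, a triple $(\sigma,x,y)$ with $(x,y)\in T^-_\sigma\times T^+_\sigma$ and $a=x+y=\Phi_\sigma(x,y)$.
\item[(ii)] For every $\varepsilon>0$, one has $\HD(L_X\cap(\nu-\varepsilon,\nu))\geq\min\{1,2D_X\}$.
\end{itemize}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{l:cone} to each $K^\pm_\sigma$ at $0$, obtaining $U$ and $\lambda$. Along a subsequence, there are integers $k_n$ with $\lambda^{-k_n}/s_n\to\rho>0$. Then $K^\pm_\sigma/s_n\to T^\pm_\sigma:=\rho U$.

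\emph{Limit points have representations.} Let $a$ be a limit point of the rescaled sets. Along a subsequence, there are closed geodesics $c_n$ of $X$ with $(\nu-m(c_n))/s_n\to a$. After translating by $\Gamma$ and extracting again, we have $m(c_n)=h_B(c_n)$ and $c_n\to c$ for a summit $\sigma=(c,B)$. By~\eqref{e:summit}, the displacements divided by $s_n$ have a limit point $(x,y)\in T^-_\sigma\times T^+_\sigma$ with $x+y=a$. The inequalities $h_{B'}(c_n)\leq h_B(c_n)$ give $\Phi_\sigma(x,y)=x+y$.

\emph{An auxiliary horseshoe.} The words of the summits have only $O(k)$ subwords of length $k$. So some loop $p$ of $X$ occurs in none of them. The concatenations of the blocks $pw$, where $w$ runs over the loops of a large fixed length at the same vertex, form a transitive subshift. Let $Y\subset X$ be a close approximation of finite type to it. Then $Y$ is a horseshoe in which every long enough word contains $p$. In particular $\max_Yf<\nu$. By taking the loops $w$ long, we can make $D_Y$ as close to $D_X$ as we wish.

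\emph{The opposite inclusion.} Fix $\sigma=(c,B)$. Call a non-zero point of $T_\sigma^\pm$ \emph{good} if its path ends in $Y$. Good points are dense, because $X$ is transitive. Let $x$ and $y$ be good. To a point $\rho u$ of either cone we associate the point of $K^\pm_\sigma$ with coordinate $\lambda^{-k_n}u$. This gives geodesics $c_n$ of $X$ with displacements $(x+o(1))s_n$ and $(y+o(1))s_n$.

Put $\tau_n=\log(1/s_n)$. At times $|\tau|\geq\tau_n+O(1)$, the word of $c_n$ follows $Y$. Join its distant future to its distant past by a path in $Y$. Since $\max_Yf<m(c_n)$ for large $n$, the values of $m$ on the resulting periodic words tend to $m(c_n)$. Hence $m(c_n)\in L_X$.

Now let $B'$ be any horoball with $h_{B'}(c_n)\geq h_B(c_n)=\nu-O(s_n)$. By~\eqref{e:summit}, the pair $(c_n,B')$ has displacements $O(s_n)$ from some summit. So the word of $c_n$ agrees with the word of that summit for a time $\tau_n-O(1)$ on both sides of $\tau_{B'}$. This stretch does not contain $p$. It therefore lies within $|\tau|\leq\tau_n+O(1)$, which forces $\tau_{B'}=O(1)$.

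It follows that $B'$ belongs to a finite set independent of $n$. For large $n$, this implies $h_{B'}(c)=\nu$. The first order expansion now gives
\[(\nu-m(c_n))/s_n\longrightarrow\Phi_\sigma(x,y).\]
The function $\Phi_\sigma$ is continuous where it is positive, and $0$ belongs to all the rescaled sets. This proves (i).

Finally, these estimates are uniform when we fix the finite paths by which $x$ and $y$ enter $Y$ and let the continuations vary. Then $x$ and $y$ range over $Y$-sets. For one large $n$, the number $\nu-m(c_n)$ is less than $\varepsilon$ and is the minimum of finitely many functions $\nu-h_{B'}$, each of the form $g(x)+g'(y)$. Lemma~\ref{l:dim} gives the lower bound $\min\{1,2D_Y\}$. Letting $D_Y\to D_X$ proves (ii).
\end{proof}

By Lemma~\ref{l:dim}, we also have $\HD(A_X)=\min\{1,2D_X\}$.

\section{Comparison of two spectra}\label{s:compare}

Let $\nu$ be an accumulation point of $L(\Gamma)$ that is the left endpoint of a gap, and let $t$ lie in this gap. Denote by $\mathcal{X}$ the set of horseshoes below $t$ with $\max_Xf=\nu$. It is finite and non-empty by Lemma~\ref{l:gap}. This section is devoted to the following statement.

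\begin{proposition}\label{p:compare}
Suppose that $D:=\max_{X\in\mathcal{X}}D_X<1/2$, and that a piece of $L(\Gamma)$ containing $\nu$ is equivalent to a piece of $L(\Gamma')$. Then, for some $X\in\mathcal{X}$, a finite index subgroup of $\Gamma_X$ lies in a $\PGL_2(\R)$-conjugate of $\Gamma'$.
\end{proposition}

Let $\psi$ be the equivalence. Then $\psi(\nu)$ is an accumulation point of $L(\Gamma')$ and the left endpoint of a gap. It has its own family $\mathcal{X}'$ of horseshoes. Apply Proposition~\ref{p:limit} to $\mathcal{X}$ with scales $s_n$, and to $\mathcal{X}'$ with scales $\psi'(\nu)s_n$. Along a common subsequence, we obtain a single set with two descriptions:
\[A=\bigcup_{X\in\mathcal{X}}A_X=\bigcup_{X'\in\mathcal{X}'}A_{X'}.\]
Every point of $A$ thus has a representation for $\Gamma$ and one for $\Gamma'$. The closed set $A$ has dimension $2D<1$, so it is nowhere dense.

\subsection{Gaps of the limit set}

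The next lemma applies to both lattices.

\begin{lemma}\label{l:endpoints}
For each compact interval $J\subset(0,\infty)$ there is $\delta>0$ with the following property. If $a\in A\cap J$ and $(a-\ell,a)\cap A=\varnothing$, then every representation $(\sigma,x,y)$ of $a$ satisfies
\[(x-\delta\ell,x)\cap T^-_\sigma=\varnothing\qquad\text{and}\qquad(y-\delta\ell,y)\cap T^+_\sigma=\varnothing.\]
\end{lemma}

\begin{proof}
Since $0\in A$, we have $\ell\leq\max J$. The set where $\Phi_\sigma(x,y)=x+y\in J$ is compact, and $\Phi_\sigma$ is $C$-Lipschitz on a neighbourhood of it, for some $C$. If $\delta$ is small and $x'\in(x-\delta\ell,x)\cap T_\sigma^-$, then
\[a-\ell<a-C\delta\ell\leq\Phi_\sigma(x',y)\leq x'+y<a.\]
This is impossible, because $\Phi_\sigma(x',y)\in A$. The argument for $y$ is the same.
\end{proof}

The union of the $A_X$ with $X\in\mathcal{X}$ and $D_X<D$ is closed and has dimension less than $2D$. Hence some open subinterval of $(0,\infty)$ avoids it and contains two points of $A$. Between these points lies a gap of $A$, and we let $a_0>0$ be its right endpoint. By construction, $a_0$ has a representation coming from a horseshoe of $\mathcal{X}$ of dimension $D$.

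By Lemma~\ref{l:endpoints}, the point $a_0$ has finitely many representations, and their coordinates are isolated from the left. Apply Lemma~\ref{l:cone} to these coordinates. This gives data $(u_j,\kappa_j,\lambda_j,U_j)$, which we index by $j=1,2$ for $\Gamma$ and by $j=3,4$ for $\Gamma'$. Since $a_0>0$, one coordinate of each representation is non-zero. By~\eqref{e:kappa}, we may choose the labels so that $\kappa_1\neq0$.

By compactness, every representation of a point $a\in A$ close to $a_0$ is close to a representation of $a_0$. Choosing one for each lattice, we find small numbers $u_j\in U_j$ with
\begin{equation}\label{e:main}
a-a_0=\frac{u_1}{1-\kappa_1u_1}+\frac{u_2}{1-\kappa_2u_2}=\frac{u_3}{1-\kappa_3u_3}+\frac{u_4}{1-\kappa_4u_4}.
\end{equation}

\subsection{Matching the poles}

We use the following theorem of Laurent~\cite{La84}. If $V\subset(\C^*)^k$ is an algebraic subvariety and $G\subset(\C^*)^k$ is a finitely generated subgroup, then $V\cap G$ is covered by finitely many translates of connected subtori, each contained in $V$.

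\begin{lemma}\label{l:poles}
Let $\theta>0$. Let $a_n>a_0$ tend to $a_0$, and suppose that each $a_n$ is the right endpoint of a gap of $A$ of length at least $\theta(a_n-a_0)$. Choose solutions of~\eqref{e:main} for $a=a_n$. Then, along a subsequence, the two representations of $a_0$ are fixed, and either $u_1=0$ or
\[\kappa_1u_1=\kappa_ju_j\quad\text{for a fixed }j\in\{2,3,4\}.\]
\end{lemma}

\begin{proof}
Pass to a subsequence on which the representations of $a_0$ and the set $S=\{j:u_j\neq0\}$ are fixed. We may assume that $1\in S$.

All terms in~\eqref{e:main} are non-negative, so $u_j\leq2(a_n-a_0)$ for large $n$. By Lemma~\ref{l:endpoints}, the set $U_j$ misses an interval of length $\theta'(a_n-a_0)$ immediately to the left of $u_j$, with $\theta'>0$ fixed. Since $0\in U_j$, we get $u_j\asymp a_n-a_0$ for $j\in S$.

In particular, $u_j$ is preceded by a gap of length at least $\theta'u_j/2$. Only finitely many points of $U_j\cap[1,\lambda_j]$ have this property. Hence $u_j\in\lambda_j^{\Z}F_j$ for a finite set $F_j$, and the points $(u_j)_{j\in S}$ lie in a finitely generated subgroup of $(\C^*)^S$.

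Clear the denominators in the second equality of~\eqref{e:main} and apply Laurent's theorem. Infinitely many of our points lie in one translate $W$ of a connected subtorus contained in the resulting variety. No denominator vanishes at these points, so the equality holds on $W$ as an identity of rational functions.

On $W$, each $u_j$ is a constant multiple of a character. The function $u_1$ is non-constant, because it tends to $0$ along our sequence. It therefore takes the value $1/\kappa_1$ on a translate $Z\subset W$ of a subtorus of codimension one. The first fraction has a pole along $Z$, so another fraction has one too. That is, $\kappa_ju_j=1$ on $Z$ for some $j\in S\setminus\{1\}$.

The characters that are constant on $Z$ form an infinite cyclic group, generated by some $\chi$. Write $u_1=C_1\chi^{e_1}$ and $u_j=C_j\chi^{e_j}$. Along our sequence, $u_1\to0$ and $u_1\asymp u_j$, which forces $e_1=e_j$. Thus $\kappa_1u_1/(\kappa_ju_j)$ is constant on $W$. Its value on $Z$ is $1$.
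\end{proof}

\subsection{End of the proof of Proposition~\ref{p:compare}}

We renormalise once more. Choose $r_n\downarrow0$ such that $(A-a_0)/r_n$ converges to a set $A^*\subset[0,\infty)$ and each $U_j/r_n$ converges to a cone $V_j$, for all representations of $a_0$.

By~\eqref{e:main}, the set $A^*$ lies in a finite union of sums $V_1+V_2$. So it has dimension at most $2D$ and is nowhere dense.

On the other hand, take a representation $(\sigma,x_0,y_0)$ of $a_0$ coming from a horseshoe of dimension $D$. Then $A^*$ contains the image of the product of the two corresponding cones under the minimum of the linear forms that realise $\Phi_\sigma(x_0,y_0)$. By Lemma~\ref{l:dim}, there is $R>0$ such that
\begin{equation}\label{e:dim}
\HD(A^*\cap[0,R])=2D.
\end{equation}

Let $(b-\ell,b)$ be a bounded gap of $A^*$. Let $a_n$ be the smallest point of $A$ with $a_n\geq a_0+r_n(b-\ell/2)$. Then $(a_n-a_0)/r_n\to b$ and, for large $n$, the point $a_n$ is preceded by a gap of length at least $r_n\ell/2$. Applying Lemma~\ref{l:poles} and passing to the limit, we find that $b$ belongs to one of the sets
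\begin{equation}\label{e:sets}
V_2,\qquad\Big(1+\frac{\kappa_2}{\kappa_1}\Big)V_2,\qquad\Big(V_1\cap\frac{\kappa_j}{\kappa_1}V_j\Big)+V_2\quad(j=3,4).
\end{equation}
As the representations of $a_0$ vary, these form a finite family of closed sets. The right endpoints of gaps are dense in $A^*\setminus\{0\}$, so this family covers $A^*$.

The sets of the first two types have dimension at most $D$. So do those of the third type with $\kappa_j/\kappa_1\leq0$, since they reduce to $V_2$. By~\eqref{e:dim}, some set
\[E=V_1\cap\frac{\kappa_j}{\kappa_1}V_j\cap[0,R],\qquad j\in\{3,4\},\quad\kappa_j/\kappa_1>0,\]
satisfies $\HD(E+(V_2\cap[0,R]))\geq2D$.

Let $X\in\mathcal{X}$ be the horseshoe of the cones $V_1$ and $V_2$. The box dimension of $V_2\cap[0,R]$ is $D_X$, so
\[2D\leq\HD(E)+D_X\leq2D_X\leq2D.\]
Hence $\HD(E)=D_X$. The set $E$ lies in an $X$-set and in an $X'$-set for some $X'\in\mathcal{X}'$. Lemma~\ref{l:BQ} completes the proof.\qed

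\section{Proofs of the rigidity theorems}\label{s:proofs}

\subsection{The modular surface}

Let $\Gamma=\Gamma(2)$, which is torsion-free and normal in $\PGL_2(\Z)$. We give it the horoballs of the modular group, so that $L(\Gamma)=L$. A geodesic with irrational endpoints can be moved by $\PGL_2(\Z)$ to one going from $-[0;d_{-1},d_{-2},\ldots]$ to $[d_0;d_1,\ldots]$, with all $d_n\geq1$. Perron's formula~\cite{CF89} then reads
\[m=\sup_{n\in\Z}\big([d_n;d_{n+1},\ldots]+[0;d_{n-1},d_{n-2},\ldots]\big).\]

We recall a classical gap. If some digit is at least $3$, then $m>3.5$. If all digits are $1$ or $2$ and $121$ occurs, then $m\geq2+2[0;1,\overline{1,2}]=2+2/\sqrt3>3.15$. Call the remaining sequences \emph{admissible}. Maximising digit by digit shows that the largest value of $m$ on them is
\[2+[0;\overline{1,2,2,2}]+[0;\overline{2,2,1,2}]=\sqrt{480}/7=:\nu.\]
The admissible sequences form an infinite mixing subshift of finite type. Inserting $11$ between longer and longer repetitions of $1222$ gives periodic ones whose values of $m$ tend to $\nu$ from below. So $\nu$ is an accumulation point of $L$, and it is the left endpoint of the gap containing $3.14$.

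\begin{lemma}\label{l:index}
For every horseshoe $X$ below $3.14$, the group $\Gamma_X$ has finite index in $\Gamma$.
\end{lemma}

\begin{proof}
Fix $z\in X$, and base the loops at its vertex at time $0$. Consider a hyperbolic element of $\Gamma$ whose oriented axis is close enough to $c(z)$ and has $m<3.14$. Its word agrees with $z$ on a long central block. By Lemma~\ref{l:gap}, this word is a loop of $X$, so the element belongs to $\Gamma_X$.

Let $g\in\PGL_2(\Z)$ move $c(z)$ to the geodesic of an admissible sequence $(d_n)$. Identify a word in the digits $d$ with the product of the matrices $\left(\begin{smallmatrix}d&1\\1&0\end{smallmatrix}\right)$. For large $k$, put
\[p=d_0\ldots d_k\,2\ldots2\qquad\text{and}\qquad q=2\ldots2\,d_{-k}\ldots d_{-1},\]
where two or three $2$'s are added to make each length even. Replacing $p$ by a suitable $(pq)^jp$, we may assume that $pq\in\Gamma$.

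Let $w$ be a concatenation of blocks $11$ and $22$ that belongs to $\Gamma$. The periodic sequence $\overline{pwq}$ is admissible, and its axis is close to $g(c(z))$, uniformly in $w$. Hence $g\Gamma_Xg^{-1}$ contains $(pwq)(pq)^{-1}=pwp^{-1}$.

The matrices $11$ and $22$ generate the commutator subgroup $G$ of $\PSL_2(\Z)$, which has index $6$~\cite{Co55}. The words $w$ above are the directed loops in the Schreier graph of $G\cap\Gamma$ in $G$. This graph is finite and strongly connected, so these loops generate $G\cap\Gamma$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main1}]
We have $\HD(L\cap(0,3.14))<1$ by~\cite{MMPV22}. So Proposition~\ref{p:limit}(ii) gives $D_X<1/2$ for every horseshoe below $3.14$. Apply Proposition~\ref{p:compare} at $\nu=\sqrt{480}/7$, and then Lemma~\ref{l:index}. A finite index subgroup of $\PSL_2(\Z)$ lies in a conjugate of $\Gamma'$, and it has finite index there because it is a lattice.
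\end{proof}

\subsection{Existence of thin pieces}

The next proof is a geometric version of the use of two-sided branching in Moreira's continuity theorem~\cite{Mo18}.

\begin{lemma}\label{l:thin}
The spectrum $L(\Gamma)$ has a smallest accumulation point $t_0$, and $\HD(L(\Gamma)\cap(0,t_0+\varepsilon))<1$ for small $\varepsilon>0$.
\end{lemma}

\begin{proof}
For large $N$, the subshift $\Sigma_N$ contains horseshoes. So $t_0$ exists by Proposition~\ref{p:limit}(ii). We claim that the subshift $\Lambda=\{z:m(c(z))\leq t_0\}$ has zero entropy.

Otherwise, $\Lambda$ carries an ergodic measure of positive entropy. Almost surely, the law of the future given the past has no atoms, and the same holds with past and future exchanged. Hence, for almost every $z$, either endpoint of $c(z)$ can be moved in either direction by arbitrarily small amounts while keeping $m\leq t_0$.

Choose coordinates with $c(z)(\tau)=ie^\tau$, where time $0$ is the entrance into $P$. In~\eqref{e:height}, we can then take $\xi=0$ and a small $\zeta$ of either sign, or $\zeta=0$ and a small $\xi$ of either sign. Fix these four perturbations. Use the first kind when $|\omega|\leq1$ and the second kind otherwise, in each case with the sign of $\omega$. We obtain $h_B(c(z))\leq t_0(1-\delta e^{-|\tau_B|})$ for all $B$, with $\delta=\delta(z)>0$. After decreasing $\delta$, this gives
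\begin{equation}\label{e:slack}
H(c(z)(\tau))\leq t_0\big(1-\delta e^{-|\tau|}\big)\qquad\text{for all }\tau\in\R.
\end{equation}

Fix $\delta$ such that~\eqref{e:slack} holds on a set of positive measure. Let $Z$ be a subset of positive measure on which a very long central block is constant. Among the words read between successive visits to $Z$, two do not commute, since otherwise almost every point of $Z$ would be periodic.

The geodesic of any concatenation of these two words follows the two corresponding geodesic segments. At time $\tau$ along a segment of length $\ell$, it is at distance at most $\delta'\max\{e^{-\tau},e^{\tau-\ell}\}$ from it, where $\delta'\to0$ as the central block gets longer. Take $\delta'<\delta/2$. The function $\log H$ is $1$-Lipschitz, and~\eqref{e:slack} holds from both ends of each segment. So $H$ is bounded by a constant less than $t_0$ on all these concatenations.

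A close approximation of finite type to this subshift is a horseshoe with $\max f<t_0$. By Proposition~\ref{p:limit}(ii), this contradicts the choice of $t_0$. The claim is proved.

Given $\theta>0$, choose $k$ such that $\Lambda$ has fewer than $e^{\theta k}$ words of length $k$. By compactness, $\{z:m(c(z))\leq t_0+\varepsilon\}$ has the same words of length $k$ when $\varepsilon$ is small. Its sets of backward and forward endpoints therefore have upper box dimension $O(\theta)$. Again by compactness, every point of $L(\Gamma)\cap(0,t_0+\varepsilon)$ equals $|g_B(\xi)-g_B(\eta)|$ for two such endpoints and one of the countably many $B$. So this set has dimension $O(\theta)$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{t:main2}}

Lemma~\ref{l:thin} provides a thin piece in every spectrum. Now let $L(\Gamma)\cap I$ be a thin piece that is equivalent to a piece of $L(\Gamma')$. Choose $t\in I\setminus L(\Gamma)$ to the right of an accumulation point lying in $I$.

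By Lemma~\ref{l:gap} and Proposition~\ref{p:limit}(ii), the largest accumulation point $\nu<t$ is the maximum of $f$ over the horseshoes below $t$. It belongs to $I$ and is the left endpoint of a gap. Since the piece is thin, Proposition~\ref{p:limit}(ii) gives $D_X<1/2$ for all $X\in\mathcal{X}$. Proposition~\ref{p:compare} applies, and a finite index subgroup of $\Gamma_X$ is non-elementary.\qed

\appendix

\section{An isospectral deformation}\label{app:flex}

For $\mu>2$, let $G_\mu$ be the group generated by $z\mapsto z+\mu$ and $z\mapsto-1/z$. The translation and its conjugate by the involution generate a subgroup of index two. Its convex core is a pair of pants $S_\mu$ with two cusps and a geodesic boundary $\beta$, whose length tends to $0$ as $\mu\to2$. We give $S_\mu$ the horoballs $G_\mu\cdot\{\im z\geq1\}$. We first need a uniform Hall ray, which we obtain by the nested interval argument of Schmidt's game.

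\begin{lemma}\label{l:ray}
There is $T$ such that, for all $\mu$ close to $2$, every $t\geq T$ is the upper limit of the height along a ray in $S_\mu$.
\end{lemma}

\begin{proof}
Consider the $G_\mu$-images of $\{\im z\geq R\}$, together with the half-planes cut off by the lifts of $\beta$. For a large fixed $R$ and $\mu$ close to $2$, these sets are at mutual distance at least $100$. Project all of them, except $\{\im z\geq R\}$, vertically to $\R$. The resulting \emph{shadows} have length less than $R/10$. An interval of length $\rho$ meets at most one shadow with length in $[\rho/100,\rho/10]$.

Start with an interval $J_0$ of length $R$. Given $J_k$ of length $\rho$, cut it into ten equal closed parts. At most six of these meet a shadow with length in $[\rho/100,\rho/10]$, or the translate of such a shadow by $-t$. Let $J_{k+1}$ be one of the other parts. If $\xi$ is the common point of the $J_k$, then neither $\xi$ nor $\xi+t$ lies in a shadow.

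The geodesic joining these two points lies in $S_\mu$ and stays within distance $1$ of the two vertical lines above them. So $h_B=t$ for the horoball at $\infty$, and $h_B\leq2eR$ for all others.

The geodesics in $S_\mu$ with non-parabolic endpoints are coded by the bi-infinite sequences $(k_j)$ of non-zero integers. As in Perron's formula, the values of $h_B$ exceeding $2$ occur among the values
\[|k_j\mu-\theta_j^--\theta_j^+|,\qquad\theta^\pm_j=\frac{1}{k_{j\pm1}\mu-\frac{1}{k_{j\pm2}\mu-\cdots}}\in(-1,1).\]
Our sequence has the value $t$ at $j=0$, and $|k_j|\mu\leq2eR+2$ for $j\neq0$. Concatenating longer and longer central blocks gives the required ray when $t\geq T:=2eR+4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main3}]
Glue two copies $S_1,S_2$ of $S_\mu$ along $\beta$ with an arbitrary twist. Let $H_j$ be the height on this four-punctured sphere defined by the horoballs of $S_j$. For $\mu$ close to $2$, shortest paths between points of $S_j$ stay in $S_j$. So the restriction of $H_j$ to $S_j$ does not depend on the twist.

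There is $\delta>0$, independent of $\mu$ close to $2$, such that $H_j\geq\delta$ on $S_j$ outside the standard collar of $\beta$. Resize the horoballs of $S_2$ so that the height becomes $H=\max\{H_1,(T/\delta)H_2\}$. The width of the collar tends to infinity as $\mu\to2$. We can therefore fix $\mu$ such that $(T/\delta)H_2<\delta$ on $S_1$ for all twists.

There are three kinds of rays.
\begin{itemize}
\item A ray that visits $S_2$ outside the collar at arbitrarily late times has $\limsup H\geq T$.
\item A ray asymptotic to $\beta$ has $\limsup H=\max_\beta H$, which does not depend on the twist.
\item Any other ray eventually stays in $S_1$ and is outside the collar at arbitrarily late times. It has $\limsup H=\limsup H_1$, which can be computed in $S_\mu$.
\end{itemize}
Thus the part of the spectrum below $T$ does not depend on the twist. By Lemma~\ref{l:ray}, the spectrum always contains $[T,\infty)$. The twists give uncountably many isometry classes, whereas each commensurability class contains only countably many.
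\end{proof}

\begin{thebibliography}{MMPV22}

\bibitem[AMU20]{AMU20} M. Artigiani, L. Marchese and C. Ulcigrai, \emph{Persistent Hall rays for Lagrange spectra at cusps of Riemann surfaces}, Ergodic Theory Dynam. Systems 40 (2020).

\bibitem[BQ11]{BQ11} Y. Benoist and J.-F. Quint, \emph{Mesures stationnaires et ferm\'es invariants des espaces homog\`enes}, Ann. of Math. 174 (2011).

\bibitem[Co55]{Co55} H. Cohn, \emph{Approach to Markoff's minimal forms through modular functions}, Ann. of Math. 61 (1955).

\bibitem[CF89]{CF89} T. Cusick and M. Flahive, \emph{The Markoff and Lagrange spectra}, Amer. Math. Soc., 1989.

\bibitem[Di85]{Di85} B. Dietz, \emph{On the gaps of the Lagrange spectrum}, Acta Arith. 45 (1985).

\bibitem[EMM26]{EMM26} H. Erazo, C. Matheus and C. G. Moreira, \emph{Boundary of the Lagrange and Markov spectra near Hall's ray}, arXiv:2611.27731.

\bibitem[Fr75]{Fr75} G. Freiman, \emph{Diophantine approximations and the geometry of numbers (Markov's problem)}, Kalinin State University, 1975.

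\bibitem[GJ00]{GJ00} E. Gutkin and C. Judge, \emph{Affine mappings of translation surfaces: geometry and arithmetic}, Duke Math. J. 103 (2000).

\bibitem[HS86]{HS86} A. Haas and C. Series, \emph{The Hurwitz constant and Diophantine approximation on Hecke groups}, J. London Math. Soc. 34 (1986).

\bibitem[Ha47]{Ha47} M. Hall, \emph{On the sum and product of continued fractions}, Ann. of Math. 48 (1947).

\bibitem[HMU15]{HMU15} P. Hubert, L. Marchese and C. Ulcigrai, \emph{Lagrange spectra in Teichm\"uller dynamics via renormalization}, Geom. Funct. Anal. 25 (2015).

\bibitem[JMM24]{JMM24} L. Jeffreys, C. Matheus and C. G. Moreira, \emph{New gaps on the Lagrange and Markov spectra}, J. Th\'eor. Nombres Bordeaux 36 (2024), 311--338.

\bibitem[KS00]{KS00} R. Kenyon and J. Smillie, \emph{Billiards on rational-angled triangles}, Comment. Math. Helv. 75 (2000).

\bibitem[La84]{La84} M. Laurent, \emph{\'Equations diophantiennes exponentielles}, Invent. Math. 78 (1984).

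\bibitem[MMPV22]{MMPV22} C. Matheus, C. G. Moreira, M. Pollicott and P. Vytnova, \emph{Hausdorff dimension of Gauss--Cantor sets and two applications to classical Lagrange and Markov spectra}, Adv. Math. 409 (2022).

\bibitem[Ma03]{Ma03} F. Maucourant, \emph{Sur les spectres de Lagrange et de Markoff des corps imaginaires quadratiques}, Ergodic Theory Dynam. Systems 23 (2003).

\bibitem[Mo96]{Mo96} C. G. Moreira, \emph{Stable intersections of Cantor sets and homoclinic bifurcations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 13 (1996).

\bibitem[Mo18]{Mo18} C. G. Moreira, \emph{Geometric properties of the Markov and Lagrange spectra}, Ann. of Math. 188 (2018).

\bibitem[Mo23]{Mo23} C. G. Moreira, \emph{Geometric properties of images of cartesian products of regular Cantor sets by differentiable real maps}, Math. Z. 303 (2023).

\bibitem[PT93]{PT93} J. Palis and F. Takens, \emph{Hyperbolicity and sensitive chaotic dynamics at homoclinic bifurcations}, Cambridge Univ. Press, 1993.

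\bibitem[PP09]{PP09} J. Parkkonen and F. Paulin, \emph{On the closedness of approximation spectra}, J. Th\'eor. Nombres Bordeaux 21 (2009).

\bibitem[SW19]{SW19} D. Simmons and B. Weiss, \emph{Random walks on homogeneous spaces and Diophantine approximation on fractals}, Invent. Math. 216 (2019).

\bibitem[Ya26]{Ya26} K. Yamada, \emph{Intervals in the Lagrange and Markov spectra}, arXiv:2612.39774.

\end{thebibliography}

\end{document}
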